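\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rmk}{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathcal E}\def\F{\mathcal F}
\def\G{\mathcal G}\def\H{\mathcal H}\def\W{\mathcal W}
\def\C{\mathcal C}\def\RR{\mathcal R}\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Nonlocal total variation and relaxed bending energy]{The convergence rate of the nonlocal total variation and the relaxed bending energy in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $\Gamma$-limit of the rate functionals attached to the Bourgain--Brezis--Mironescu approximation of the total variation. In every dimension $d\ge3$, and on the whole of $L^1(\R^d)$, it is the lower semicontinuous envelope of a Willmore-type energy of the level sets. The proof rests on a density theorem: every varifold limit of embedded hypersurfaces with bounded area and $L^2$-bounded second fundamental form is also a strong limit of embedded hypersurfaces.
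\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the second term in the expansion, as $h\searrow0$, of
\[
\F_h(u):=\int_{\R^d}\int_{\R^d}K(z)\frac{|u(x+hz)-u(x)|}{h|z|}\,dx\,dz,\qquad u\in BV(\R^d).
\]
We assume that $d\ge3$, and that $K\ge0$ is radial with $0<\int K(z)(1+|z|^2)\,dz<\infty$. The first term is $\F_0(u):=\int K(z)\,|\hat z\cdot Du|(\R^d)\,dz$, where $\hat z=z/|z|$. It is a multiple of the total variation; see Bourgain, Brezis, and Mironescu \cite{BBM}, D\'avila \cite{Da}, and Ponce \cite{P}.

Chambolle, Novaga, and Pagliari \cite{CNP} introduced the rate functionals
\[
\E_h:=\frac{\F_0-\F_h}{h^2}
\]
for a general convex function $f$ of the difference quotient. For strongly convex $f$ they found a $\Gamma$-limit defined on $H^2$. They singled out the case $f(t)=|t|$, which their method excludes, for its link with liquid drop models \cite{MS}. In that case $\E_h$ is a superposition of differences between the perimeter and a nonlocal perimeter. Muratov, Novaga, and Simon \cite{MNS} have since treated planar sets with the Yukawa kernel, and obtained the relaxed elastica functional of \cite{BDP,BM}. Other regimes, in which no local curvature energy appears, are studied in \cite{KS,MP}.

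We settle the case $f(t)=|t|$ in all dimensions $d\ge3$, for arbitrary functions and arbitrary sets. Let
\[
\G_h(u):=|Du|(\R^d)+\E_h(u),
\]
extended by $+\infty$ to $L^1(\R^d)\setminus BV(\R^d)$. With $\omega_j$ the volume of the unit ball of $\R^j$, let
\[
Q(A):=c_K\big((\tr A)^2+2|A|^2\big),\qquad c_K:=\frac{\omega_{d-1}}{12\,d(d+1)\,\omega_d}\int_{\R^d}K(z)|z|^2dz .
\]
We prove (Theorem \ref{main}) that \emph{$\G_h$ $\Gamma$-converges in $L^1(\R^d)$ to the lower semicontinuous envelope $\overline\W$ of}
\[
\W(u):=\int_{\{\nabla u\ne0\}}|\nabla u|\big(1+Q(A_u)\big)\,dx,\qquad u\in C_c^\infty(\R^d),
\]
where $A_u$ is the second fundamental form of the level sets. Energies of this kind, and their relaxation, are studied in \cite{AM,MN}.

For approximations of bending energies one often identifies the $\Gamma$-limit only at sets with $C^2$ boundary, as in \cite{RS}. At a general set there is a further obstruction. A sequence with bounded energy may develop necks of size $h$. Each has a cost of order one per unit of $(d-3)$-dimensional measure, and this cost is not the one given by $Q$. One must show that necks are never useful. When $d\ge4$ they can concentrate on diffuse sets, inside stacks of sheets whose multiplicity is unbounded.

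We remove the obstruction with a purely geometric result (Theorem \ref{density}): \emph{if embedded hypersurfaces converge to a varifold with bounded area and bounded $\int|A|^2$, then other embedded hypersurfaces converge to it with no loss in either quantity}. No bound on the multiplicity or on the topology is assumed. To our knowledge, neither theorem was known for $d\ge4$.

In Section \ref{cross} we express $\E_h$ through the number of times that a segment crosses an interface, and we replace sets of bounded energy with smooth ones. The underlying one-dimensional estimate is the quadratic case of the one in \cite{CNP}. Measuring flatness by multiple crossings goes back to \cite{CKN,CSV}. Section \ref{dens} proves the density theorem. There we adapt to hypersurfaces the retractions onto random skeleta used for Sobolev maps \cite{Be,Ha,BPV}, and an interpolation in the spirit of \cite{Lu}. The essential point is that all estimates are independent of the number of sheets. The $\Gamma$-limit is computed in Section \ref{gamma}.

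\section{Crossings of segments and curvature}\label{cross}
We put $n:=d-1$, and write $x=(x',t)$ for points and $\nu=(\nu',\nu_d)$ for unit normals. We write $K(s)$ for the radial profile of $K$. The constant $c_K$ is chosen so that
\begin{equation}\label{Q}
Q(A)=\frac1{12}\int_0^\infty K(s)s^{d+1}ds\int_{\{|\tau|=1,\ \tau\perp\nu\}}(A\tau\cdot\tau)^2d\tau .
\end{equation}

A \emph{curvature varifold} is an integral $n$-varifold $V$, with weight $\mu$, that carries a symmetric matrix field $A\in L^2_{\rm loc}(\mu)$ with $A\nu=0$. The field changes sign with $\nu$ and satisfies
\begin{equation}\label{ibp}
\int\big(\nabla^V\varphi-(\tr A)\,\varphi\,\nu\big)\,d\mu=0,\qquad \nabla^V\varphi:=(\mathrm{Id}-\nu\otimes\nu)\nabla_x\varphi+A\nabla_\nu\varphi,
\end{equation}
for every $\varphi(x,\nu)$ of class $C^1_c$ that is even in $\nu$. For such a $V$, and in particular for a smooth hypersurface, we set
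\[
W(V):=\int(1+Q(A))\,d\mu.
\]
We use Hutchinson's compactness theorem \cite{Hu}. It states that a sequence of curvature varifolds with locally bounded $W$ subconverges to a curvature varifold, that the fields $A$ converge weakly, and that $W$ is lower semicontinuous on open sets.

We shall twice need the following consequence of Kato's inequality.

\begin{lemma}\label{kato}
If $g$ is smooth and $0\le\zeta\in C_c^\infty$, then
\[
\int_\R\int_{\{g=\theta\}}\zeta|A|^2d\H^n\,d\theta\le\int\big(\zeta|\nabla\Delta g|+|\Delta\zeta||\nabla g|\big)\,dx .
\]
\end{lemma}
\begin{proof}
Let $X=\nabla g$ and $w=(|X|^2+\eps)^{1/2}$. Then $\Delta w\ge-|\Delta X|+w^{-1}|X|^2|\nabla\hat X|^2$, and $|A|\le|\nabla\hat X|$. Integrate against $\zeta$, let $\eps\searrow0$, and use the coarea formula.
\end{proof}

Let $E$ have finite perimeter, and write $\E_h(E)$ for $\E_h(\chi_E)$. Let $N_E(x,y)$ be the number of jumps of $\chi_E$ on the segment $[x,y]$. For a weight $\psi\ge0$, put
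\[
\Delta_s(E,\psi):=\frac1s\int_{\mathbb S^n}\int_{\R^d}\psi(p)\,2\Big\lfloor\frac{N_E(p-se/2,\,p+se/2)}2\Big\rfloor dp\,de .
\]
The quantity $|\chi_E(x)-\chi_E(y)|$ is the parity of $N_E(x,y)$, so slicing gives
\begin{equation}\label{slice}
\E_h(E)=h^{-2}\int_0^\infty K(s)s^n\Delta_{hs}(E,1)\,ds .
\end{equation}

Now let $v$ be Lipschitz on $(-s/2,s/2)$, and let $N(m,b)$ count the crossings of its graph with the line of slope $m$ and intercept $b$. Integrating first in $b$, we get
\begin{equation}\label{var}
\begin{split}
\frac1s\iint2\Big\lfloor\frac N2\Big\rfloor db\,dm&=\int_\R\Big(\fint|v'-m|-\Big|\fint v'-m\Big|\Big)dm\\
&=\fint v'^2-\Big(\fint v'\Big)^2\ge\frac{s^2}{12}\Big(\fint\omega(\sigma/s)\,v''(\sigma)\,d\sigma\Big)^2,
\end{split}
\end{equation}
where $\omega(\sigma):=6(\frac14-\sigma^2)$. The last step is the Cauchy--Schwarz inequality against the function $\sigma$, followed by an integration by parts. Only slopes between $\inf v'$ and $\sup v'$ contribute to the integral.

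\subsection{Pointwise limit}
\begin{prop}\label{point}
If $\partial E$ is smooth and compact, then $\G_h(E)\to W(\partial E)$.
\end{prop}
\begin{proof}
Take a partition of unity subordinate to charts in which $\partial E$ is the graph of a function $v$ with $|\nabla v|\le\eps$. For small $s$, a segment of length $s$ that crosses $\partial E$ twice has slope at most $\eps$. Parametrize it by its horizontal direction $\tau$, its slope $m$, and its midpoint $(p',b)$. The Jacobian is $1+O(\eps)$, and the horizontal length lies in $[(1-\eps)s,s]$.

The number $\lfloor N/2\rfloor$ increases with the segment, and the variance in \eqref{var} equals $s^2(\partial_\tau^2v)^2/12+o(s^2)$. Letting $s\searrow0$ and then $\eps\searrow0$, we find
\[
s^{-2}\Delta_s(E,1)\to\frac1{12}\int_{\partial E}\int(A\tau\cdot\tau)^2d\tau\,d\H^n.
\]
Moreover $\Delta_s(E,1)\le C\H^n(\partial E)$ for all $s$, so $s^{-2}\Delta_s(E,1)$ is bounded. We conclude by \eqref{Q}, \eqref{slice}, and dominated convergence.
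\end{proof}

\subsection{Lower bound}
Replacing $K$ with $\lambda^{-d-2}K(\cdot/\lambda)$ reparametrizes the family $\E_h$ and preserves $c_K$. We may therefore suppose that $K$ has positive mass outside $B_{100}$.

Fix a smooth, radial, radially nonincreasing mollifier $\rho$ supported in $\overline B_1$. Put $\rho_0:=\int\rho(x',0)\,dx'$ and $\bar\rho:=\rho(\cdot,0)/\rho_0$. Fix also an integer $L\ge50$. Let $\omega_L$ be the piecewise affine interpolant of $\omega$ on $L$ equal subintervals of $[-\frac12,\frac12]$, so that $\int\omega_L=1-L^{-2}$. If $\gamma$ is the geodesic of a hypersurface that leaves $y$ in the direction $\tau$, we set
\[
\bar A_s(y,\tau):=\int\omega_L(\sigma)\,(A\gamma'\cdot\gamma')(s\sigma)\,d\sigma .
\]

We first work with $h=1$. Let
\[
D(y):=\iint_{\{x,z\in B_{4L}(y),\ |x-z|\le50\}}\lfloor N_E(x,z)/2\rfloor\,dx\,dz .
\]
Prolonging segments, we see from \eqref{slice} that $\int D(y)\,dy\le C_L\E_1(E)$. The same holds with any larger ball in place of $B_{4L}$.

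Let $g:=\rho*\chi_E$ and $S:=\{g=\theta\}$, where $|\theta-\frac12|\le\eta$. We call $y\in S$ \emph{good} if $D(y)\le\eta$. In this subsection, $o(1)$ denotes a quantity that vanishes as $\eta\searrow0$ for fixed $L$, uniformly in everything else.

\begin{lemma}\label{flat}
If $\eta$ is small and $y$ is good, then:
\begin{enumerate}
\item $S\cap B_3(y)$ is a smooth graph of slope $o(1)$, $|\nabla g(y)|=(1+o(1))\rho_0$, and $|A(y)|^2\le C_LD(y)$;
\item for $1/L\le s\le L/2$,
\[
\Delta_s\big(E,\rho(\cdot-y)/\rho_0\big)\ge\frac{s^2}{12}\int\bar A_s(y,\tau)^2d\tau-o(1)D(y).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y=0$, $D=D(0)$, and $B'=\{|x'|<L\}$.

\emph{Step 1: $E$ is nearly a subgraph.} By Crofton's formula, $D\le1$ bounds the perimeter locally. Also, $D$ is lower semicontinuous in $L^1$. If $D=0$, then in each ball of radius $25$ contained in $B_{4L}$ both $E$ and its complement are convex, up to null sets. By compactness, and after a rotation, $E$ is therefore $o(1)$-close in measure to $\{t<0\}$ in $\{|x'|<2L,\ |t|<10\}$.

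Fix a small $\alpha>0$. Let $p\in E$ be a point of a slightly smaller cylinder, at height at least $\alpha$. For at least half of the vectors $z\in B_{\alpha/2}$, both $p\pm z$ lie outside $E$. Almost every such segment has two jumps. Hence these points $p$ have measure at most $C_\alpha D$. The same is true of the points outside $E$ at height at most $-\alpha$.

By averaging, we can tilt the vertical direction by at most $\alpha/L$ so that the vertical lines with two jumps in $\{|t|<5\}$ have measure at most $C_\alpha D$. Now let $\alpha\to0$ slowly with $\eta$. We obtain a set $G\subset B'$ with $|B'\setminus G|\le D^{2/3}$, and a function $v$ with $\sup_G|v|=o(1)$, such that
\[
E=\{t<v(x')\}\quad\text{in }G\times(-5,5).
\]

\emph{Step 2: $v$ is nearly affine.} Let $a,b,\frac{a+b}2\in G$ with $|a-b|\le40$, and put $\delta=v(a)+v(b)-2v(\frac{a+b}2)$. Suppose that $\delta<0$; the other case is symmetric. A segment from $(a,t_1)$ to $(b,t_2)$ has two jumps if $t_1>v(a)$, $t_2>v(b)$, and $t_1+t_2<2v(\frac{a+b}2)$. These conditions define a triangle of area $\delta^2/2$. Thus $\iint\delta^2\,da\,db\le2D$.

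Let $l$ be the best affine approximation of $v$ in $L^2(G)$, and let $w:=(v-l)\chi_G$. On $L^2(B')$ consider the quadratic form
\[
\iint_{|a-b|\le40}|w(a)+w(b)-2w(\tfrac{a+b}2)|^2\,da\,db.
\]
It is a compact perturbation of a coercive form, and it vanishes only on affine functions. It is therefore coercive on their orthogonal complement, to which $w$ belongs. The triples with a point outside $G$ contribute at most $C_L|B'\setminus G|\,\|w\|_2^2$, which can be absorbed. Hence $\|w\|_2^2\le C_LD$.

For $|x'|<L-1$ and $|t|<3$, Taylor's formula now gives, in the $C^2$ norm,
\[
g(x)=\rho*\chi_{\{t<l\}}(x)+\int\rho\big(x'-z',t-l(z')\big)\,w(z')\,dz'+O(D^{2/3}).
\]
Since $l=o(1)$, in this region $S$ is the graph of a function that is $o(1)$ in $C^1$. Its Hessian is
\begin{equation}\label{hess}
\nabla^2(\bar\rho*w)+o(1)\sqrt D .
\end{equation}
This proves (1).

\emph{Step 3: proof of (2).} Consider the segments of length $s$ with horizontal direction $\tau$, slope $m=o(1)$, and midpoint $(p',b)$ with $b=o(1)$. Each of them lies over $L+1$ equally spaced points that are centred at $p'$ and span a length $s'=(1-o(1))s$. If all these points belong to $G$, almost every such segment has at least as many jumps as it has crossings with the polygon that interpolates $v$ at those points.

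The polygon has heights and slopes $o(1)$, so \eqref{var} applies to it. Therefore
\[
\Delta_s(E,\rho/\rho_0)\ge(1-o(1))\frac{s^2}{12}\int d\tau\int_{G_\tau}(\bar\rho(p')-o(1))_+\,|\Lambda_\tau w(p')|^2\,dp'.
\]
Here $G_\tau$ is the set of those $p'$ for which all the $L+1$ points lie in $G$. The operator $\Lambda_\tau$ is the finite difference operator that acts on smooth functions as
\[
\Lambda_\tau w(p')=\int\omega_L(\sigma)\,\partial_\tau^2w(p'+s'\sigma\tau)\,d\sigma.
\]

Apply Jensen's inequality in $p'$. In the resulting average we may replace $G_\tau$ with the whole space, and the weight with $\bar\rho$, at the price of an error $o(1)\|w\|_2$. The average then becomes $\Lambda_\tau(\bar\rho*w)(0)$. By \eqref{hess}, and because $|\nabla^3(\bar\rho*w)|\le C_L\sqrt D$, this equals $\pm\bar A_s(0,\tau)+o(1)\sqrt D$.
\end{proof}

\begin{prop}\label{lower}
For every $\eps>0$ there is $\eta>0$ with the following property. Let $h\searrow0$ along a sequence. Let $E_h$ be sets with finite measure or with complement of finite measure, and suppose that $\sup\G_h(E_h)<\infty$. Let $I\subset(\frac12,\frac12+\eta)$ be an interval. Then there are $\theta_h\in I$ such that
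\[
S_h:=\{h^{-d}\rho(\cdot/h)*\chi_{E_h}=\theta_h\}
\]
is a compact regular level set and $\sup W(S_h)<\infty$. Moreover, if $S_h\to V$ along a subsequence, then along that subsequence
\[
W(V)\le(1+\eps)\liminf\G_h(E_h).
\]
\end{prop}
\begin{proof}
Rescale so that $h=1$. The points with $D>\eta$ are covered by at most $C_L\E_1(E)/\eta$ unit balls. We have $\|g\|_{C^3}\le C$. By Lemma \ref{kato} and Sard's theorem, there is thus a regular value $\theta\in I$ for which the integral of $1+|A|^2$ over the points of $S$ that are not good is at most $C_{L,\eta,I}\E_1(E)$.

Let $S^{\rm g}$ be the good part of $S$. By Lemma \ref{flat}(1),
\[
\int_{S^{\rm g}}(D+|A|^2)\,d\H^n\le C_L\E_1(E),\qquad \sup_p\int_{S^{\rm g}}\rho(p-y)\,d\H^n(y)\le(1+o(1))\rho_0 .
\]
We integrate over $S^{\rm g}$ the inequality $|\nabla g|\le\rho*|D\chi_E|$ and the inequality in Lemma \ref{flat}(2). Back in the original scale, we find that $W(S_h)$ is bounded, that $\H^n(S_h\setminus S_h^{\rm g})=O(h^2)$, and that
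\begin{gather*}
\H^n(S_h^{\rm g})\le(1+o(1))\,|D\chi_{E_h}|(\R^d),\\
\int_{1/L}^{L/2}\frac{K(s)s^{d+1}}{12}\int_{S_h^{\rm g}}\int\bar A_{hs}^2\,d\tau\,d\H^n\,ds\le(1+o(1))\,\E_h(E_h).
\end{gather*}

The geodesic flow of $S_h$ preserves $d\H^n\,d\tau$. In time $hs$ it moves $(y,\tau,\nu)$ by $O(h)$ in $L^2$, because $A$ is bounded in $L^2$. Consequently $\bar A_{hs}$ is bounded in $L^2$, and it converges weakly to $(1-L^{-2})A\tau\cdot\tau$, where $A$ now belongs to $V$. Restricting to $S_h^{\rm g}$ does not change this limit.

We conclude by weak lower semicontinuity, Fatou's lemma in $s$, and \eqref{Q}, choosing first $L$ large and then $\eta$ small.
\end{proof}

\section{Strong approximation in arbitrary dimension}\label{dens}
A \emph{smooth step function} is a map $u\colon\R^d\to\Z$ that is locally constant off a smooth, properly embedded hypersurface $S_u$, across which it jumps by one. Equivalently, $u=\lfloor g\rfloor$ for a smooth $g$ that has all integers as regular values. Such functions $g$ can be patched by partitions of unity. Every closed embedded hypersurface is the jump set of a smooth step function, namely the indicator of the region that it bounds.

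\begin{thm}\label{density}
Let $u_k$ be smooth step functions with $\sup W(S_{u_k})<\infty$. Suppose that $u_k\to u_0\in L^1(\R^d)$ in $L^1_{\rm loc}$, and that $S_{u_k}\to V_0$ as varifolds. Then there are compactly supported smooth step functions $u_k'$ such that
\[
u_k'\to u_0\ \text{ in }L^1(\R^d),\qquad S_{u_k'}\to V_0,\qquad W(S_{u_k'})\to W(V_0).
\]
\end{thm}

We shall argue that an optimal sequence cannot lose energy in the limit. At almost every point where energy is lost, there are scales at which the hypersurfaces are very flat in comparison with the loss (Lemmas \ref{tilt} and \ref{mono}). At those scales the loss can be cut out (Lemma \ref{surgery}).

\subsection{Flatness estimates}
The first lemma expresses embeddedness in a quantitative form. Its constant does not depend on the area of $S$.

\begin{lemma}\label{tilt}
If $S$ is a smooth, properly embedded hypersurface, then in suitable orthonormal coordinates
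\[
\int_{S\cap B_1}(|\nu'|^2+t^2)\,d\H^n\le C\int_{S\cap B_{18}}\big((x\cdot\nu)^2+\min\{|A|,|A|^2\}\big)\,d\H^n .
\]
\end{lemma}
\begin{proof}
Let $y\in S\cap B_1$, and let $e$ be a unit vector with $|\nu(y)\cdot e|\ge\frac12$. Denote by $\pi$ the projection onto $e^\perp$. The affine tangent plane at $y$ is the graph over $e^\perp$ of an affine function $l_y$, and $|l_y(0)|\le2|y\cdot\nu(y)|$.

Given $p,q\in e^\perp\cap B_1$, we lift the polygonal path $\pi y\to p\to q$ to $S$, starting at $y$, for as long as $|\nu\cdot e|>\frac14$. The lift has length at most $16$. Let $a(y;e,p,q)$ be the minimum of $1$ and the integral of $|A|$ along it. If $a<\frac14$, the lift is complete, and its heights over $p$ and $q$ differ from $l_y(p)$ and $l_y(q)$ by at most $Ca$. In any case, $a^2$ is at most $C$ times the integral of $\min\{|A|,|A|^2\}$ along the lift.

Fix $e$, the displacements $p-\pi y$ and $q-p$, and a time along the path. The map that sends $y$ to the lifted point is injective, by uniqueness of lifts, and it preserves the measure $|\nu\cdot e|\H^n$. Hence $b(y)^2:=\iiint a^2\,dp\,dq\,de$ satisfies
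\[
\int_{S\cap B_1}b^2\,d\H^n\le C\int_{S\cap B_{18}}\min\{|A|,|A|^2\}\,d\H^n.
\]

Take two points $y,\tilde y\in S\cap B_1$. The directions $e$ that are admissible for both have measure bounded below. For such an $e$, let $l=l_y-l_{\tilde y}$. Two lifts of $[p,q]$ cannot exchange their order, because they would meet and then coincide. Thus
\[
\min\{l(p),-l(q)\}\le C(a+\tilde a);
\]
this is trivially true if one of the lifts is incomplete. If $|\nabla l|\ge4|l(0)|$, the left-hand side exceeds $|\nabla l|/4$ for a fixed fraction of the pairs $(p,q)$. Averaging in $p$, $q$, and $e$, we get
\[
|\nu(y)\wedge\nu(\tilde y)|\le C\big(k(y)+k(\tilde y)\big),\qquad k(y):=|y\cdot\nu(y)|+b(y).
\]
Choose $\tilde y$ so that $k(\tilde y)^2$ does not exceed the mean of $k^2$ on $S\cap B_1$, and take $\nu(\tilde y)$ as the vertical direction. Since $|t|\le|x\cdot\nu|+2|\nu'|$ in $B_1$, the claim follows.
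\end{proof}

For a curvature varifold we define
\[
F(r):=r^{-n-2}\int_{B_r}(x\cdot\nu)^2d\mu,\qquad a(r):=r^{2-n}\int_{B_r}|A|^2d\mu.
\]
A bar over such a function denotes its supremum on $(0,r]$.

\begin{lemma}\label{mono}
\begin{enumerate}
\item For $r<r_0$,
\[
\int_r^{r_0}F(s)\frac{ds}s\le r_0^{-n}\mu(B_{r_0})+C\int_r^{r_0}a(s)\frac{ds}s.
\]
\item If $F(r)\to0$ and $a(r)\to0$ as $r\searrow0$, then for every $\eps>0$ and all small $r$,
\[
\bar F(r)\le\eps\bar F(4r)+C_\eps\bar a(4r).
\]
\item If $F(r)\to0$, $a(r)=o(r^2)$, and $\int_{B_r}|\nu'|^2d\mu=o(r^n)$, then
\[
\int_{B_r}(|\nu'|^2+t^2/r^2)\,d\mu=o(r^{n+2}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma=(1-|x|^2/r^2)_+$ and $J(r)=r^{-n}\int\gamma\varphi\,d\mu$. Testing \eqref{ibp} with the components of $\gamma\varphi x$ gives the monotonicity identity
\[
rJ'(r)=r^{-n}\int_{B_r}\Big(2\varphi\frac{(x\cdot\nu)^2}{r^2}+\gamma\,x\cdot\nabla^V\varphi-\gamma\varphi\,(\tr A)\,x\cdot\nu\Big)d\mu .
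\]
For $\varphi=1$ we get $rJ'\ge2F-C\sqrt{Fa}\ge F-Ca$, which yields (1).

For (2), take $\varphi=(x\cdot\nu)^2$, so that $|\nabla^V\varphi|\le2|x\cdot\nu||x||A|$. We use the Sobolev inequality
\[
\|\psi\|_{L^{n/(n-1)}(\mu)}\le C\int(|\nabla^V\psi|+|A|\psi)\,d\mu,\qquad 0\le\psi(x,\nu)\in C^1_c.
\]
It follows by applying Allard's isoperimetric inequality \cite[7.1]{Al} to the restrictions of $V$ to the superlevel sets of $\psi$, whose first variations are controlled by \eqref{ibp}. Applied to a cutoff of $\varphi$, it gives
\[
r^{-n-4}\int_{B_r}\varphi^2d\mu\le C\big(F(2r)+a(2r)\big)^{n/(n-1)}.
\]
Hence
\[
J'(r)\le Cr\Big(\big(F(2r)+a(2r)\big)^{n/(n-1)}+\sqrt{F(r)a(r)}\Big).
\]
Since $J(0^+)=0$ and $r^2F(r/2)\le CJ(r)$, integration gives (2).

Under the hypotheses of (3), iterating (2) gives $F(r)=o(r^2)$. For $\varphi=|\nu'|^2$ we have $rJ'\le2F+C\sqrt{Ja}$ and $J(0^+)=0$. Thus $\bar J(r)\le o(r^2)+o(r)\bar J(r)^{1/2}$, that is, $J(r)=o(r^2)$. Finally, $|t|\le|x\cdot\nu|+2|x||\nu'|$.
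\end{proof}

\subsection{Surgery}
Given a smooth step function $u$ with jump set $S$, we let
\[
\beta:=\min\{1,|\nu'|+|t|\},\qquad \kappa:=(|A|^2+\beta^2)\,\H^n\llcorner S .
\]
Notice that sheets lying flat on $\{t=0\}$ do not contribute to $\kappa$.

\begin{lemma}\label{surgery}
There are constants $C$, $C_0$, $\eps_0>0$, depending only on $d$, with the following properties. Let $R\ge2C_0$ and $U=[-R,R]^d$. Let $\C$ be the open $C_0$-neighbourhood of $\partial U$, let $\RR=U\cup\C$, and let $\eps>0$. In both statements below, $u'$ is a smooth step function with jump set $S'$, and $u'=u$ at all points at distance at least $C_0-1$ from $U$.
\begin{enumerate}
\item[(a)] Let $d\ge4$, and let $Z$ be compact with $\H^{n-2}(Z)=0$. There is an open set $O\supset Z$ such that, for every $u$, there is $u'$ with
\[
\int_{S'\cap\RR}|A'|^2\le C\kappa(\C)+C\kappa(U\setminus O)+\eps,\qquad \H^n(S'\cap\RR)\le C\H^n(S\cap\RR)+\eps .
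\]
\item[(b)] If $\int_{S\cap\C}(\beta^2+\beta|A|)\le\eps_0$, there is $u'$ with
\[
\int_{S'\cap\C}|A'|^2\le C\kappa(\C)+\eps,\qquad \H^n(S'\cap\C)\le C\H^n(S\cap\C)+\eps .
\]
In $U\setminus\C$, the set $S'$ consists of $q\le C\H^n(S\cap\C)$ horizontal planes, at heights in $(-\eps,\eps)$.
\end{enumerate}
Statement {\rm(b)} also holds when $U$ is replaced with the closure of its complement.
\end{lemma}
\begin{proof}
\emph{Step 1: a retraction that preserves $\{t=0\}$.} Let $X^j$ be the $j$-skeleton of the grid of unit cubes centred at the points of $\Z^d$. Let $\Sigma^j$ be the set of points with at least $j$ integer coordinates, and let $\varrho:=\min\{1,\dist(\cdot,\Sigma^4)\}$.

In case (a), let $Y$ and $Y'$ be the closed neighbourhoods of $U$ of radii $10d$ and $5d$. In case (b), take the same neighbourhoods of $\partial U$. Put $\Sigma:=\Sigma^4\cap Y$, which is empty if $d=3$.

Let $c=c(d)$ be small. We mollify the function $\min\{1,\,c\dist(\cdot,\Sigma),\,c+c\dist(\cdot,Y)\}$ at a scale proportional to its value. This gives a smooth function $\ell\colon\R^d\setminus\Sigma\to(0,1]$, equal to $1$ at distance more than $2/c$ from $Y$, such that
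\[
\ell\ge\tfrac c2\varrho,\qquad \ell\le2c\varrho\ \text{ on }Y',\qquad |\nabla\ell|\le\tfrac1{4d},\qquad |\nabla^j\ell|\le C\ell^{1-j}\quad(j\le3).
\]
We may assume that $\ell$ does not depend on $t$ where $|t|\le\ell(x',0)$. To achieve this, replace the argument $t$ with $t\,\xi(|t|/\ell(x',0))$, where $\xi$ is smooth, $\xi=0$ on $[0,1]$, and $\xi=1$ on $[2,\infty)$.

Choose an even smooth $\varphi\ge0$ with $\{\varphi>0\}=(-\frac34,\frac34)$ and $\sum_{m\in\Z}\varphi(\cdot-m)=1$. Define
\[
\Phi_i(x):=\int_\R\varphi(s)\Big(\lfloor x_i-\ell(x)s\rfloor+\frac12\Big)ds,\qquad a_i:=\frac1\ell\sum_{m\in\Z}\varphi\Big(\frac{x_i-m}\ell\Big).
\]
The map $\Phi$ is smooth off $\Sigma$, it moves points by a bounded amount, and it is the identity where $\ell=1$. If $\dist(x_i,\Z)\ge\ell$, then $\Phi_i(x)\in\Z+\frac12$. Therefore
\begin{equation}\label{skel}
\Phi(Y'\setminus\Sigma)\subset X^3,\qquad \Phi(x)\in X^2\ \text{ if }\dist(x,\Sigma^3)\ge2\ell(x).
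\end{equation}
Moreover, $\{|\Phi_d|<\frac14\}=\{|t|<\ell/4\}$, and on this set
\begin{equation}\label{prod}
\Phi(x)=\big(\phi(x'),\,t/\ell(x')\big),\qquad |\nabla^j\phi|\le C\ell^{-j}.
\end{equation}
We have $|\nabla\Phi_i-a_ie_i|\le a_i/(4d)$. Since $\varphi'^2\le C\varphi$, we also have $|\nabla^2\Phi_i|^2\le C\ell^{-3}a_i$. Hence, for every unit vector $\nu$,
\begin{equation}\label{dom}
\jmath:=|\nabla\Phi^{T}\nu|\ \text{ is comparable to }\ \sum_ia_i|\nu_i|,\qquad |\nu\cdot\nabla^2\Phi|^2\le C\ell^{-3}\jmath .
\end{equation}
The set $\Sigma^4$ has codimension $4$, and its trace on $\{t=0\}$ has codimension $3$ in that plane. So the integrals
\begin{equation}\label{int}
\int\ell^{-3}dx\quad\text{and}\quad\int\ell(x',0)^{-2}dx'\quad\text{over unit balls are uniformly bounded.}
\end{equation}

\emph{Step 2: a random perturbation.} Consider the vector fields $\varsigma e_i$ for $i<d$, and $b(t)\varsigma e_d$. Here $\varsigma$ ranges over $1,\sin x_1,\cos x_1,\dots,\sin x_d,\cos x_d$. The function $b$ is smooth, vanishes for $|t|\le\frac1{32}$, and equals $1$ for $|t|\ge\frac1{16}$.

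Let $\Psi$ be the identity plus a combination of these fields. The coefficients are independent and uniformly distributed in a small interval that depends only on $d$. We cut the combination off outside the $10d$-neighbourhood of $\{\ell<1\}$. This determines $C_0$.

The diffeomorphism $\Psi$ preserves heights near $\{t=0\}$. Hence it changes $\beta$ by a bounded factor, and the curvature of $\Psi(S)$ is at most $C(|A|+\beta)$. We split $S$ into three parts:
\[
S_1=\{|t|\le\tfrac1{16},\ |\nu'|\le\tfrac1{16}\},\quad S_2=\{|t|\le\tfrac1{16},\ |\nu'|>\tfrac1{16}\},\quad S_3=\{|t|>\tfrac1{16}\}.
\]
Away from the cutoff, the fields with $\varsigma=1$ act on $S_3$ by arbitrary translations, and on $S_1\cup S_2$ they include the horizontal translations.

At a given point of $S_2\cup S_3$, the new normal has a law with bounded density on $\mathbb S^n$. On $S_2$ this remains true when the coefficients of the vertical fields, and hence the new height, are fixed. Indeed, there is an index $i$, with $i<d$ on $S_2$, for which $|\nu_i|$ is bounded below and the $i$-th row of $\nabla\Psi$ has bounded density. Given the other rows, that row is a function of $(\nabla\Psi)^{-T}\nu$ with bounded Jacobian.

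By Sard's theorem, $\Psi(S)$ is almost surely transversal to all the faces of the grid near $\{\ell<1\}$. By \eqref{dom}, $\Phi^{-1}(\Psi(S))$ is then a smooth hypersurface off $\Sigma$.

\emph{Step 3: the expected energy.} We claim that, for every Borel set $T\subset S$, the set $T'=\Phi^{-1}(\Psi(T))$ satisfies
\begin{equation}\label{exp}
\mathbb E\int_{T'}|A'|^2\le C\kappa(T),\qquad \mathbb E\,\H^n(T')\le C\H^n(T).
\end{equation}
This is clear where $\Phi$ is the identity, so we may ignore the cutoff. Let $\nu$ and $A_\Psi$ refer to $\Psi(S)$ at $\Phi(x)$, and let $P$ be the projection onto $(\nabla\Phi^T\nu)^\perp$. The chain rule and \eqref{dom} give
\[
\jmath|A'|^2\le C|A_\Psi|^2\,\frac{|\nabla\Phi\,P|^4}{\jmath}+C\ell^{-3}.
\]

Let $s_1\ge s_2$ be the two largest singular values of $\nabla\Phi$, and let $\alpha=s_2/s_1$. In the singular bases we have $|\nabla\Phi\,P|\le Cs_1\min\{1,\alpha/|\nu_1|\}$ and $2\jmath\ge s_1(|\nu_1|+\alpha|\nu_2|)$. The integral
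\[
\int_{\mathbb S^n}\frac{\min\{1,\alpha/|\nu_1|\}^4}{|\nu_1|+\alpha|\nu_2|}\,d\nu
\]
is bounded uniformly in $\alpha$, as one sees by splitting it at $|\nu_1|=\alpha$. Therefore
\begin{equation}\label{avg}
\int_{\mathbb S^n}\frac{|\nabla\Phi\,P|^4}\jmath\,d\nu\le C\ell^{-3}.
\end{equation}

For a piece of hypersurface $T_0$ and a function $H\ge0$, the coarea formula gives
\begin{align*}
\int_{\R^d}dz\int_{\Phi^{-1}(T_0+z)}H\,d\H^n&=\int_{T_0}\int_{\R^d}H\jmath\,dx\,d\H^n(y),\\
\int_{\R^n}dz'\int_{\Phi^{-1}(T_0+(z',0))}H\,d\H^n&=\int_{T_0}\int_{\R^n}H\jmath\ell\,dx'\,d\H^n(y).
\end{align*}
In the second formula we assume that $T_0\subset\{|t|<\frac14\}$, and the integrand is evaluated at $x=(x',\ell(x')y_d)$; see \eqref{prod}. For bounded translations, only the points $x$ at bounded distance from $y$ contribute.

On $S_3$ we use the first formula, and on $S_2$ the second. We then average over the normal by \eqref{avg}, and integrate in $x$ or $x'$ by \eqref{int}. This proves the curvature bound on $S_2\cup S_3$, because $\beta\ge\frac1{16}$ there.

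On $S_1$, the hypersurface $\Psi(S)$ is locally the graph of a function $v$, and its preimage is the graph of $\ell\,v\circ\phi$. The latter has bounded slope, and its Hessian is at most
\begin{equation}\label{graph}
C\ell^{-1}\big(|v|+|\nabla v|+|\nabla^2v|\big)\circ\phi .
\end{equation}
The second formula and \eqref{int} give the curvature bound on $S_1$. The area bound follows in the same way from $\jmath\le C/\ell$.

\emph{Step 4: case {\rm(a)}.} The probability that $\Psi$ maps a given ball of radius $s$, centred in $U$, onto a set that meets $X^3$ is at most $Cs^{d-3}$. Horizontal translations suffice for this near $\{t=0\}$, where $X^3$ is vertical. As $d-3=n-2$, there is an open set $O\supset Z$ such that $\Psi(O\cap U)\cap X^3=\emptyset$ with probability at least $\frac34$.

On this event, \eqref{skel} shows that $\Psi(O\cap U\setminus\C)$ has empty preimage under $\Phi$. We apply \eqref{exp} to the remaining part of $S\cap\RR$. By Markov's inequality, for some $\Psi$ the function $u'=u\circ\Psi^{-1}\circ\Phi$ satisfies the required bounds. It is a smooth step function off $\Sigma$.

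\emph{Step 5: case {\rm(b)}.} Let $X$ be the union of the $2$-faces of the cubes that meet $Y'$. We claim that, with probability at least $\frac34$, we have $\beta<\beta_0$ on $\Psi(S)\cap X$. Here $\beta_0$ is a small constant, chosen so that such points come from $S_1$.

Suppose that a face, lying in the plane $\Pi$, contains a point with $\beta\ge\beta_0$. Follow the curve $\Psi(S)\cap\Pi$ through that point. Along it $|\beta'|\le1+|A|$, and its curvature is at most $|A|/|\nu_\Pi|$, where $\nu_\Pi$ is the projection of $\nu$ onto $\Pi$. Either $\beta$ drops to $\beta_0/2$ within unit length, or it stays above $\beta_0/2$ on an arc of unit length or on a closed curve. In each case the integral of $(\beta^2+\beta|A|)/|\nu_\Pi|$ over the slice, within unit distance of the face, is bounded below.

By the coarea formula, the expected sum of these integrals over all faces is at most $C\int_{S\cap\C}(\beta^2+\beta|A|)$. The claim follows if $\eps_0$ is small.

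On this event, $\Psi(S)$ misses the horizontal faces of $X$. The trace of $X$ on $\{t=0\}$ is a connected graph. So, near $X$, the hypersurface $\Psi(S)$ consists of $q$ ordered graphs $v_1<\dots<v_q$ over a neighbourhood of that trace. Choose very small constants $c_1<\dots<c_q$. Let $u^\flat$ be the function of $t$ that jumps at these heights and takes the same sequence of values as $u\circ\Psi^{-1}$ does across the graphs.

By a partition of unity, there is a smooth $\tilde g$ on $\R^d\times[0,1]$ with the following properties. We have $\lfloor\tilde g(\cdot,1)\rfloor=u\circ\Psi^{-1}$ and $\lfloor\tilde g(\cdot,0)\rfloor=u^\flat$. Near $X$, the function $\lfloor\tilde g(\cdot,s)\rfloor$ jumps on the graphs of $sv_j+(1-s)c_j$. In all three cases the integers are regular values.

The set $\Sigma^3$ is a union of closed unit cells of dimension $d-3$. The distances from a point to two distinct cells add up to at least $\varrho/C$. Take the indicator of the set of points whose nearest cell has its centre outside $U$, and mollify it at scale $c_1'\varrho$, with $c\ll c_1'\ll1$. As in Step 1, make the result independent of $t$ where $|t|\le\ell$.

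We obtain a function $\chi$ that equals $1$ outside $U\cup Y'$ and $0$ in $U\setminus Y'$, with $|\nabla^j\chi|\le C\ell^{-j}$. On $\{0<\chi<1\}$ we have $\dist(\cdot,\Sigma^3)\ge2\ell$. By \eqref{skel}, $\Phi$ maps this set into $X$. We define
\[
u':=\lfloor\tilde g(\Phi,\chi)\rfloor .
\]
Where $\chi=1$, this is the function $u\circ\Psi^{-1}\circ\Phi$, and \eqref{exp} applies. Elsewhere its jump set consists of the graphs of
\[
\ell\,\big(\chi\,v_j\circ\phi+(1-\chi)c_j\big),\qquad j=1,\dots,q.
\]
These have bounded slope. Their Hessians obey \eqref{graph} up to an additional term $C|c_j|/\ell$. So the estimate of Step 3 for $S_1$ applies to them, with an error that vanishes with the $c_j$.

Finally, $q$ is the number of points of $\Psi(S)$ over each vertex of the trace of $X$. Summing over these vertices, whose number is comparable to $R^{n-1}$, we see that $qR^{n-1}$ has expectation at most $C\H^n(S\cap\C)$ on our event. This bounds both $q$ and the area of the graphs in $\C$. Markov's inequality gives a $\Psi$ for which all the bounds hold.

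\emph{Step 6: removing $\Sigma$.} In both cases $u'=\lfloor G\rfloor$ off $\Sigma$, where $G$ is a fixed smooth function of $\Phi$ or of $(\Phi,\chi)$. Near $\Sigma$ we have
\[
|\nabla^jG|\le C'\ell^{-j}\quad(0\le j\le3),\qquad |\nabla G|\ge\frac1{C'\ell}\quad\text{where }\dist(G,\Z)\le\frac1{C'},
\]
with $C'$ depending on $u$ and $\Psi$. The lower bound follows from \eqref{dom}, transversality, and compactness. Indeed, for small $\ell$ the number $\ell a_i$ is a continuous function of $\Phi_i$ that vanishes only at half-integers. Where $\chi<1$, the bound follows from \eqref{prod}.

With $\xi$ as in Step 1, consider the smooth functions
\[
\xi(\ell/\delta)\,G+\tfrac12\big(1-\xi(\ell/\delta)\big)-\theta\big(1-\xi(\ell/4\delta)\big),\qquad 0<\theta<\theta_0 .
\]
They differ from $G$ only in $\{\ell\le8\delta\}$, a set of volume $O(\delta^4)$. Let $\theta_0$ be small, independently of $\delta$. In $\{2\delta\le\ell\le8\delta\}$, their integer level sets are regular, with curvature $O(1/\delta)$ and area $O(\delta^3)$. In $\{\ell\le3\delta\}$, Lemma \ref{kato} and the coarea formula bound the average in $\theta$ of $\int(1+|A|^2)$ by $O(\delta^4\cdot\delta^{-3})$. A suitable $\theta$ thus gives a smooth step function, at an extra cost $O(\delta)$.
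\end{proof}

\subsection{Proof of the density theorem}
\begin{proof}[Proof of Theorem \ref{density}]
\emph{Step 1: an optimal sequence.} We call $(u,V,\lambda)$ a \emph{limit} if there are smooth step functions $u_k$, with jump sets $S_k$, such that $u_k\to u$ in $L^1_{\rm loc}$, $S_k\to V$, and
\[
\lambda_k:=(1+Q(A_k))\,\H^n\llcorner S_k\to\lambda
\]
weakly as Radon measures. Its \emph{defect} is the measure $m:=\lambda-(1+Q(A))\mu\ge0$.

Let $\mathsf d(\mu,\mu_0)$ be the supremum of $\int\psi\,d(\mu-\mu_0)$ over the compactly supported $1$-Lipschitz functions with $|\psi|\le1$. For $\vartheta\in(0,1)$, we minimize over all limits the functional
\[
W(V)+\vartheta\,m(\R^d)+\vartheta^{-1}\big(\|u-u_0\|_{L^1}+\mathsf d(\mu,\mu_0)\big).
\]
The first two terms add up to $(1-\vartheta)W(V)+\vartheta\lambda(\R^d)$. By lower semicontinuity and a diagonal argument, a minimizer $(u,V,\lambda)$ exists. A subsequence of the given sequence provides a competitor, so the minimum is at most $W(V_0)+C\vartheta$, with $C$ independent of $\vartheta$.

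We claim that $m=0$. Suppose that we modify the $u_k$ in a fixed compact subset of a bounded open set $\RR$, and obtain a limit $(u',V',\lambda')$. Minimality and Poincar\'e's inequality give
\begin{equation}\label{min}
\begin{split}
\int_\RR(1+Q(A))\,d\mu+\vartheta m(\RR)\le\lambda'(\RR)&+\vartheta^{-1}|\mu(\RR)-\mu'(\RR)|\\
&+C\vartheta^{-1}\diam(\RR)\,(\mu(\RR)+\mu'(\RR)).
\end{split}
\end{equation}

\emph{Step 2: good radii.} Let $\sigma$ be the absolutely continuous part of $\lambda$ with respect to $\mu$, and suppose that $\lambda\ne\sigma$. Almost every point for $\lambda-\sigma$ has the following properties, which we state for the origin. With $e(r):=r^{2-n}\lambda(B_r)$,
\begin{equation}\label{typ}
\sigma(B_r)=o(\lambda(B_r)),\qquad\limsup_{r\searrow0}r^{-d}\lambda(B_r)>0,
\end{equation}
and one of two alternatives holds:
\begin{enumerate}
\item[(a)] the origin is a $\lambda$-density point of a compact set $Z$ with $\H^{n-2}(Z)=0$;
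\item[(b)] $e(r)$ is bounded as $r\searrow0$.
\end{enumerate}
Indeed, the points where $e$ is unbounded form an $\H^{n-2}$-null set, which is empty if $d=3$. Note also that $a(r)=o(e(r))$.

Let $L=60\sqrt d$ and $M_0=2L^8$. We claim that there are radii $r\searrow0$ along which
\begin{equation}\label{good}
e(Lr)\le M_0\,e(r),\qquad F(Lr)=o(e(r)).
\end{equation}
Otherwise there is a constant $M$ such that, for all small $r$,
\begin{equation}\label{rec}
e(r)\le MF(Lr)+M_0^{-1}e(Lr).
\end{equation}
Integrating, we get $\int_r^{r_0}e\,ds/s\le C(r_0)+2M\int_r^{r_0}F\,ds/s$. We combine this with Lemma \ref{mono}(1) and with $a=o(e)$. For small $r_0$, both integrals then remain bounded as $r\searrow0$. Hence $e(r)\to0$ and $F(r)\to0$.

Lemma \ref{mono}(2) now gives $\bar F(r)\le\eps(\bar F+\bar e)(Lr)$ for every $\eps>0$ and all small $r$. Together with \eqref{rec}, this yields
\[
(\bar e+\bar F)(r)\le L^{-8}(\bar e+\bar F)(L^2r)
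\]
for small $r$. So $e(r)=O(r^4)$, that is, $\lambda(B_r)=O(r^{d+1})$. This contradicts \eqref{typ}.

\emph{Step 3: the defect has no singular part.} Take $r$ as in \eqref{good}. Any weak limit of the measures $\min\{|A_k|/r,|A_k|^2\}\,\H^n\llcorner S_k$ is absolutely continuous with respect to $\mu$, by the Cauchy--Schwarz inequality. It is also at most $C\lambda$, and hence at most $C\sigma$. We apply Lemma \ref{tilt} to $S_k$ at scale $3\sqrt d\,r$, and pass to a subsequence along which the vertical directions converge. In suitable coordinates,
\begin{equation}\label{exc}
\begin{split}
\limsup_k\,r^{-2}\int_{S_k\cap B_{3\sqrt dr}}\Big(|\nu'|^2+\frac{t^2}{r^2}\Big)&\le Cr^{n-2}F(Lr)+C\sigma(B_{Lr})\\
&=o(\lambda(B_r)).
\end{split}
\end{equation}

Fix a large $R$, and use $r/R$ as the unit of length in Lemma \ref{surgery}. Among the cubes of half-side between $r$ and $2r$, choose $U$ so that
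\[
\lambda(\overline\C)\le C\lambda(B_{Lr})/R\le C\lambda(B_r)/R.
\]
We apply to $u_k$ the part of Lemma \ref{surgery} that corresponds to alternative (a) or (b). In case (a), we have $\lambda(U\setminus O)=o(\lambda(B_r))$. In case (b), since $e$ is bounded, \eqref{exc} and the Cauchy--Schwarz inequality give the smallness hypothesis for small $r$ and large $k$. In both cases, as $r\searrow0$ with $R$ fixed,
\begin{gather*}
\mu'(\RR)\le C_R\,\mu(B_{Lr})=o(\lambda(B_r)),\\
\lambda'(\RR)\le\frac CR\lambda(B_r)+o(\lambda(B_r)).
\end{gather*}
On the other hand, $m(\RR)\ge(1-o(1))\lambda(B_r)$. This contradicts \eqref{min} if $R$ is large compared with $1/\vartheta$. Hence $\lambda\ll\mu$.

\emph{Step 4: the defect vanishes.} Suppose that $m\ne0$. We choose a Lebesgue point of $\nu\otimes\nu$, of $A$ in the $L^2$ sense, and of $dm/d\mu$, at which $dm/d\mu>0$ and $\mu$ has an approximate tangent plane with multiplicity $\Theta$. Say that the point is the origin and the plane is $\{t=0\}$.

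Let $p$ be the quadratic form whose graph has second fundamental form $A(0)$ at the origin. We change coordinates by $(x',t)\mapsto(x',t-p(x'))$. Under a diffeomorphism, the second fundamental form transforms affinely, with coefficients continuous in $(x,\nu)$. The image of $V$ therefore satisfies $a(r)=o(r^2)$, and Lemma \ref{mono}(3) applies to it.

In the new coordinates we apply Lemma \ref{surgery}(b), with unit of length $r/R$ and $U=[-r,r]^d$. Then we transform back. We have $\lambda(\overline\C)\le C_1r^n/R$ for small $r$, where $C_1$ depends on the point but not on $R$. In $U\setminus\C$, the new hypersurfaces are vertical translates of the graph of $p$. Hence
\[
\lambda'(\RR)\le\big(1+Q(A(0))\big)\mu'(\RR)+C_2\,r^n/R+o(r^n),
\]
with $C_2$ independent of $R$.

Dilate $V'$ by $1/r$ and let $r\searrow0$. The masses stay locally bounded, and the curvatures tend to zero in $L^2_{\rm loc}$. So any limit is stationary, and outside a bounded set it coincides with the plane $\{t=0\}$ taken with multiplicity $\Theta$. By the convex hull property and the constancy theorem \cite{Si}, it coincides with that multiple of the plane everywhere. Thus $\mu'(\RR)=\mu(\RR)+o(r^n)$.

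Now \eqref{min} gives $\vartheta m(\RR)\le C_2r^n/R+o(r^n)$. For large $R$ this contradicts the choice of the point. Hence $m=0$.

\emph{Step 5: conclusion.} It remains to cut off what escapes to infinity. Let $U$ be the closure of the complement of a cube so large that $\lambda(\overline\RR)$, and the $L^1$ norm of $u$ in a unit neighbourhood of $\RR$, are very small. For large $k$, Lemma \ref{surgery}(b) applies to $u_k$ and gives $q=0$.

Thus $u_k'$ is constant in $U\setminus\C$. Its variation in $\C$ is small, and it agrees with $u_k$ on the inner side of $\C$. By Poincar\'e's inequality, its $L^1$ norm in a unit neighbourhood of $\C$ is small. In particular, the constant is zero.

Since $m=0$, we have found compactly supported smooth step functions whose energy exceeds $W(V)$ by arbitrarily little. They are arbitrarily close to $u$ in $L^1$, and their area measures are arbitrarily close to $\mu$ for $\mathsf d$. By Step 1,
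\[
W(V)\le W(V_0)+C\vartheta,\qquad \|u-u_0\|_{L^1}+\mathsf d(\mu,\mu_0)\le C\vartheta.
\]
We let $\vartheta\searrow0$ and take a diagonal sequence. An integral varifold is determined by its weight, so the jump sets converge to $V_0$. Their energies converge to $W(V_0)$ by lower semicontinuity.
\end{proof}

\section{The $\Gamma$-limit}\label{gamma}
We let $\overline\W$ be the lower semicontinuous envelope in $L^1(\R^d)$ of the functional $\W$, defined on $C_c^\infty(\R^d)$. For a set $E$ of finite measure, we put
\[
\overline W(E):=\inf\Big\{\liminf_kW(\partial E_k):\ E_k\text{ smooth and bounded},\ |E_k\triangle E|\to0\Big\}.
\]

\begin{thm}\label{main}
Let $d\ge3$, and let $K\ge0$ be radial with $0<\int K(1+|z|^2)\,dz<\infty$. For every $u\in L^1(\R^d)$ the following statements hold.
\begin{enumerate}
\item If $u_h\to u$ in $L^1(\R^d)$, then $\overline\W(u)\le\liminf_{h\searrow0}\G_h(u_h)$.
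\item There are $u_h\to u$ in $L^1(\R^d)$ such that $\limsup_{h\searrow0}\G_h(u_h)\le\overline\W(u)$.
\item If $u=\chi_E$, then $\overline\W(u)=\overline W(E)$, and the $u_h$ in {\rm(2)} can be taken to be indicators of smooth bounded sets.
\end{enumerate}
\end{thm}
\begin{proof}
By the coarea formula, $\G_h(u)=\int_\R\G_h(\{u>t\})\,dt$. For smooth $u$ we also have $\W(u)=\int_\R W(\{u=t\})\,dt$. Given $\delta>0$, $J\in\mathbb N$, and $s\in(0,\delta)$, put
\[
u^s:=\sum_{j=0}^J\chi_{\{u>j\delta+s\}}-\sum_{j=-J}^{-1}\chi_{\{u\le j\delta+s\}} .
\]
Then
\begin{equation}\label{disc}
\fint_0^\delta\|\delta u^s-u\|_{L^1}\,ds\le2\int\min\{|u|,\delta\}+\int(|u|-J\delta)_+ ,
\end{equation}
and the right-hand side vanishes as $\delta\to0$ and $J\delta\to\infty$.

We begin with (2). Let $u\in C_c^\infty$. For almost every $s$, the function $u^s$ is a smooth step function, and $\G_h(\delta u^s)\to\delta W(S_{u^s})$ by Proposition \ref{point}. The average in $s$ of this limit is at most $\W(u)$. The $\Gamma$-upper limit is lower semicontinuous. By \eqref{disc} it is therefore at most $\W$ on $C_c^\infty$, and hence at most $\overline\W$ everywhere.

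For (1), pass to a sequence along which $\G_h(u_h)$ converges to the lower limit $\Lambda$, which we may assume finite. We may also assume that $\{u_h>t\}\to\{u>t\}$ in measure for almost every $t$. Fix $\eps>0$. By \eqref{disc} and Fatou's lemma, we can choose $\delta$, $J$, $s$, and a further subsequence, such that the sets $E_h^j:=\{u_h>j\delta+s\}$ converge in measure, each $\G_h(E_h^j)$ converges, and
\[
\|\delta u^s-u\|_{L^1}\le\eps,\qquad \delta\sum_{|j|\le J}\lim\G_h(E_h^j)\le\Lambda+\eps .
\]

Apply Proposition \ref{lower} to each $E_h^j$, with disjoint intervals $I_j$ that increase with $j$. The resulting superlevel sets of the mollified indicators are nested, and their boundaries are disjoint. They differ from the $E_h^j$ by a volume $O(h)$. They thus define smooth step functions that converge to $u^s$ in $L^1$ and have bounded energy.

Along a subsequence, the jump sets converge to $V=\sum_jV^j$, where $V^j$ is the limit of the $j$-th boundary. The second fundamental form of $V$ is the weighted average of those of the $V^j$. By the convexity of $Q$,
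\[
\delta W(V)\le\delta\sum_jW(V^j)\le(1+\eps)(\Lambda+\eps).
\]
Theorem \ref{density} now gives compactly supported smooth step functions $w_k\to u^s$ with $W(S_{w_k})\to W(V)$. Spreading each jump of $w_k$ over nearby parallel hypersurfaces, we see that $\overline\W(\delta w_k)\le\delta W(S_{w_k})$. Hence
\[
\overline\W(\delta u^s)\le(1+\eps)(\Lambda+\eps).
\]
Letting $\eps\searrow0$, we obtain (1).

For (3), let $u_k\in C_c^\infty$ converge to $\chi_E$ in $L^1$. For almost every $t\in(0,1)$, the sets $\{u_k>t\}$ are smooth and bounded, and they converge to $E$. Fatou's lemma gives $\overline W(E)\le\overline\W(\chi_E)$. Conversely, Proposition \ref{point} and a diagonal argument provide smooth bounded sets $E_h\to E$ with $\limsup\G_h(E_h)\le\overline W(E)$. By (1), the two envelopes agree.
\end{proof}

We end with three remarks.

\begin{rmk}
Theorem \ref{density} gives a formula for the limit. If $\overline W(E)$ is finite, it is the minimum of $W(V)$ over the varifold limits $V$ of boundaries of smooth bounded sets that converge to $E$ with bounded energy. For such a $V$ we have $\mu\ge|D\chi_E|$, and $A$ is the approximate differential of the normal \cite{Ma}. It follows that $\overline W(E)=W(\partial E)$ when $\partial E$ is smooth and compact.
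\end{rmk}

\begin{rmk}
Let $G\ge0$ be a radial kernel with $\int G(z)(1+|z|^3)\,dz<\infty$, such as the Yukawa potential. At fixed volume, the repulsion $\iint_{E\times E}G((x-y)/h)\,dx\,dy$ is a constant minus a positive multiple of $\F_h(\chi_E)$, with $K=|z|G$. A volume constraint can be restored in recovery sequences by dilations. So Theorem \ref{main}(3) gives the large mass limit of the critically screened liquid drop model in every dimension $d\ge3$. This is the counterpart of the planar result of \cite{MNS}.
\end{rmk}

\begin{rmk}
Theorem \ref{density} shows that the weak and the strong sequential closures of embedded hypersurfaces coincide. It does not describe this common closure intrinsically, as is done for planar curves in \cite{BM}, and we leave that question open.
\end{rmk}

\end{document}
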